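\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\HH}{\mathbf H}
\newcommand{\II}{\mathbf I}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\title[Averages over plane curves]
{A sharp testing theorem for averages over plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study averages over an arbitrary smooth $N$-parameter family of plane curves, with no curvature assumption.
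We prove that, for $(N+1)/2\le p\le q$ and every measure $\mu$ on the parameter space, the $L^p$--$L^q(\mu)$ bounds are determined up to the boundary by indicator functions of curvilinear rectangles.
The threshold $(N+1)/2$ is sharp.
Consequently, Knapp examples determine, up to the boundary, the $L^p$-improving range of the local maximal operator of every smooth family with any number of nonredundant parameters.
For axis dilations of a generic tilted ellipse, this range is a quadrilateral instead of the triangle known for circles.
The proof is based on a two-ends Furstenberg inequality for curves, with exponent $(N+1)/2$.
\end{abstract}
\maketitle

\section{Introduction}

Let $N\ge2$ and $\Omega=[0,1]^N$. Let $(\omega,u)\mapsto\phi_\omega(u)$ be a smooth real function on a neighborhood of $\Omega\times[0,1]$, and define
\[
 \A f(\omega)=\int_0^1f(u,\phi_\omega(u))\,du .
\]
After localization, averages over any smooth family of regular plane curves are dominated by finitely many operators of this form. The family is called \emph{cinematic} if the Wronskian in $u$ of $\partial_{\omega_1}\phi_\omega,\dots,\partial_{\omega_N}\phi_\omega$ never vanishes. Our main results do not assume this.

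\subsection{The testing condition}
For $\omega_0\in\Omega$, an interval $I\subset[0,1]$, and $h>0$, define the \emph{plank}
\[
 T(\omega_0,I,h)=\{\omega\in\Omega:|\phi_\omega-\phi_{\omega_0}|\le h\text{ on }I\}.
\]
Its curves run through a curvilinear rectangle of area $2|I|h$. If $\mu$ is a finite measure on $\Omega$ and $\A$ maps $L^p(\R^2)$ to $L^q(\mu)$, then the indicators of these rectangles, the Knapp examples, show that
\begin{equation}\label{eq:testing}
 [\mu]_{p,q}=\sup_{\omega_0,I,h}
 \frac{|I|\,\mu(T(\omega_0,I,h))^{1/q}}{(|I|h)^{1/p}}
\end{equation}
is finite. We write $[\mu]^\delta_{p,q}$ for the supremum restricted to $|I|,h\ge\delta$.

Much of the theory of planar maximal averages establishes the converse for particular families and measures. For circles this includes the theorems of Bourgain~\cite{Bourgain}, Wolff~\cite{Wolff}, Schlag~\cite{Schlag}, and Schlag--Sogge~\cite{SS}. For cinematic families and one-dimensional measures, Zahl~\cite{Zahl} proved the $L^N$ bound with a loss $\delta^{-\eps}$ at scale $\delta$; see Pramanik--Yang--Zahl~\cite{PYZ} for $N=3$. Ellipses were studied by Lee--Lee--Oh~\cite{LLO}. Recently, Lee--Lee--Lee--Oh~\cite{LLLO} found the $L^p$--$L^q$ range, up to the boundary, for axis dilations of a circle. That family fails to be cinematic at the vertices of the ellipses. Their method depends on the position of these points, and they left other curves open.

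In this paper we prove the converse for all families and all measures, in the optimal range of $p$.

\subsection{Arbitrary measures}
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(N+1)/2\le p_0<q_0<\infty$, and suppose $[\mu]_{p_0,q_0}\le1$. If $p>p_0$ and $1\le q<q_0$, then
\[
 \|\A f\|_{L^q(\mu)}\le C\|f\|_{L^p(\R^2)}
\]
for continuous $f$, with $C$ independent of $\mu$.
\end{theorem}

It rests on a single-scale estimate, which also covers $p=q$.

\begin{theorem}\label{thm:scale}
Let $(N+1)/2\le p\le q<\infty$ and $\eps>0$. For every dyadic $\delta\in(0,1)$, every finite measure $\mu$ on $\Omega$, and every $f$ constant on dyadic $\delta$-squares,
\begin{equation}\label{eq:scale}
 \|\A f\|_{L^q(\mu)}\le C_\eps\delta^{-\eps}[\mu]^\delta_{p,q}\|f\|_p .
\end{equation}
If $1<p=q<(N+1)/2$, this fails for small $\eps$ when $\phi_\omega$ is the polynomial of degree at most $N-1$ with coefficients $\omega$.
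\end{theorem}

\subsection{Maximal operators}
Let $N=d+2$ with $d\ge1$. Write $\omega=(x,t)\in[0,1]^2\times[0,1]^d$ and $\pi(x,t)=x$. For a nonempty closed set $\mathcal E\subset[0,1]^d$, put
\[
 \M_{\mathcal E}f(x)=\sup_{t\in\mathcal E}|\A f(x,t)|.
\]
The \emph{Knapp set} $\mathcal K_{\mathcal E}$ is the convex set of $(1/p,1/q)\in[0,1]^2$ for which
\[
 |I|\,\bigl|\pi\bigl(T(\omega_0,I,h)\cap(\R^2\times\mathcal E)\bigr)\bigr|^{1/q}
 \lesssim(|I|h)^{1/p}
\]
uniformly over all planks. We omit $\mathcal E$ when it is the whole cube. The operator $\M_{\mathcal E}$ is unbounded from $L^p$ to $L^q$ outside $\mathcal K_{\mathcal E}$.

\begin{theorem}\label{thm:maximal}
Suppose that the Wronskian of $\partial_{t_1}\phi_\omega,\dots,\partial_{t_d}\phi_\omega$ is not identically zero. If $p\le q$ and $(1/p,1/q)\in\operatorname{int}\mathcal K$, then $\M$ is bounded from $L^p$ to $L^q$.

For an arbitrary family and an arbitrary $\mathcal E$, the same holds for $\M_{\mathcal E}$ and $\mathcal K_{\mathcal E}$ when $p>(d+3)/2$.
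\end{theorem}

The first hypothesis says only that no parameter is redundant. The family may degenerate on any set, even to infinite order, and finding its $L^p$-improving range is reduced to measuring planks. We carry this out in two cases.

\begin{corollary}\label{cor:cinematic}
Suppose that the family is cinematic and that $\mu(B)\lesssim r^\beta$ for all balls $B$ of radius $r$, where $1<\beta\le(N+1)/2$. Then $\A$ maps $L^p$ to $L^p(\mu)$ for $p>N+1-\beta$. In particular, $\M$ is bounded on $L^p$ for $p>d+1$.
\end{corollary}

The last range is sharp up to the endpoint. Chang--Chen--Guo--Shen--Yang--Zahl~\cite{CCGSYZ} obtained $p>d+2$ for $d\ge2$ and asked for the sharp range.

Next, for a smooth closed regular curve $\gamma$ with nonvanishing curvature, let
\[
 \M^\gamma f(x)=\sup_{t\in[1,2]^2}\int
 |f(x_1+t_1\gamma_1(\theta),x_2+t_2\gamma_2(\theta))|\,d\theta,
 \qquad x\in\R^2 .
\]
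Let $W$ be the Wronskian of $\gamma_1',\gamma_2',\gamma_1\gamma_2',\gamma_2\gamma_1'$, and let $W_0$ be the Wronskian of the last two functions.

\begin{theorem}\label{thm:axis}
Suppose that the zeros of $W$ are simple, that $\gamma_1'\gamma_2'\ne0$ at each of them, and that $W_0\ne0$ at one of them at least. Then $\M^\gamma$ is bounded from $L^p$ to $L^q$ when $(1/p,1/q)$ is in the interior of
\[
 \conv\left\{(0,0),\left(\frac14,\frac18\right),
 \left(\frac3{10},\frac15\right),\left(\frac13,\frac13\right)\right\},
\]
and it is unbounded outside this quadrilateral.
\end{theorem}

For example, take the tilted ellipse
\[
 \gamma(\theta)=c+(A\cos\theta+B\sin\theta,\ A\cos\theta-B\sin\theta),\qquad A>B>0 .
\]
The four functions span the same space as $1,\cos\theta,\sin\theta,\sin2\theta$. Thus $W$ is a multiple of $\cos2\theta$, and $\gamma_1'\gamma_2'=(A^2-B^2)/2$ at its zeros. At each zero, $W_0$ is a polynomial in $c$ with a nonzero $c_1c_2$ term. Theorem~\ref{thm:axis} therefore applies for all $c$ outside a conic. In particular, the triangles of~\cite{LLLO} are not stable under small perturbations of the circle.

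\subsection{Strategy of the proof}
Put $k=N-1$. Section~\ref{sec:frequency} deduces Theorem~\ref{thm:main} from \eqref{eq:scale} by decoupling. Section~\ref{sec:reduction} reduces \eqref{eq:scale} to the following geometric estimate.

\begin{theorem}[Two-ends inequality]\label{thm:twoends}
Let $k\ge1$, $C_0\ge1$, and $\eta,\eps>0$. Let $\F$ be a finite subset of the ball of radius $C_0$ in $C^{k+1}([0,1])$ such that
\begin{equation}\label{eq:cinematic}
 \|\phi-\psi\|_{C^{k+1}}\le C_0\inf_{u}\max_{0\le j\le k}
 |\phi^{(j)}(u)-\psi^{(j)}(u)|,\qquad\phi,\psi\in\F .
\end{equation}
Let $\mu$ be a measure on $\F$ giving mass at most $Kh$ to every uniform-norm ball of radius $h\ge\delta$, and let $E$ be a union of dyadic $\delta$-squares. Suppose that $E$ contains the graph of each $\phi\in\F$ over a union $Y_\phi$ of dyadic $\delta$-intervals, with
\[
 |Y_\phi|\ge\alpha>0,\qquad
 |Y_\phi\cap J|\le C_0|J|^\eta|Y_\phi|\quad\text{for all intervals }J .
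\]
Then
\[
 |E|\gtrsim_{k,C_0,\eta,\eps}\delta^\eps\alpha^{1+k/2}K^{-1}\mu(\F).
\]
\end{theorem}

For lines this is the two-ends Furstenberg inequality of Wang--Wu~\cite{WW}, which O'Regan--Wu--Yi~\cite{OWY} extended to transversal families ($k=1$). Without the two-ends condition on $Y_\phi$, the correct exponent is Zahl's $1+k$.

\subsubsection*{Entropy of jets}
We choose a random curve $\phi$ and a random $u\in Y_\phi$, and record $\phi(u),\dots,\phi^{(k)}(u)$ at independently chosen precisions. At almost every level, the resulting entropy is linear to first order in the precisions, with a rate $t_j$ for the $j$th derivative. Moving $u$ projects the pair $(\phi^{(j)},\phi^{(j+1)})$ to a line. The planar theorem of Ren--Wang~\cite{RW} then gives $t_j\ge\min\{1,t_{j+1}+s\}$ whenever $t_{j+1}>0$, where $s$ is the local dimension of $Y_\phi$.

\subsubsection*{Irregular families}
This inequality is empty where the rates vanish, so it cannot simply be integrated. We instead minimize the entropy minus a linear function of the precisions. At a minimizer, a suitable derivative has a positive rate. This rate can only grow when we forget information about $u$ and the lower derivatives. The local inequality therefore stays effective along a whole path toward coarser scales; see Lemma~\ref{lem:descent}.

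\subsubsection*{Degenerate families}
An $N$-dimensional semialgebraic family splits into pieces that satisfy \eqref{eq:cinematic} outside boundedly many short intervals. Under the two-ends condition these intervals can be discarded. Degeneracies thus enter only through \eqref{eq:testing}.

\subsection{Related results and extensions}
For circles, restricted sets of radii and fractal measures were studied in~\cite{RS} and~\cite{HKL}. Sharp $L^p$-improving bounds for cinematic families with an additional transversality condition are announced in~\cite{LLLO}. Lifting curves to their jets is central to~\cite{Zahl}, and related restricted projections are treated in~\cite{GGW}. Our use of entropy at many scales is modeled on local entropy averages~\cite{HS} and on the branching functions in~\cite{OS,RW}.

We do not decide the estimates on the boundary of the Knapp set, and we do not treat $q<p$ or submanifolds of $\R^n$ with $n\ge3$.

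\subsubsection*{Organization}
Sections~\ref{sec:frequency} and~\ref{sec:reduction} contain the two reductions. Sections~\ref{sec:local} and~\ref{sec:twoends} prove Theorem~\ref{thm:twoends}. Section~\ref{sec:necessary} gives the necessary conditions, and Section~\ref{sec:applications} treats the maximal operators.

\subsubsection*{Notation}
Implicit constants may depend on the family, the exponents, and $\eps$. They never depend on $\mu$ or on the scales. In a factor $\delta^{C\eps}$, the constant $C$ is independent of $\eps$. The letters $s,t,x,\lambda$ have a separate meaning in Sections~\ref{sec:local} and~\ref{sec:twoends}.

\section{Frequency reduction}\label{sec:frequency}
We deduce Theorem~\ref{thm:main} from \eqref{eq:scale}. Let $\kappa=q_0/p_0>1$. The hypothesis reads
\begin{equation}\label{eq:plankmass}
 \mu(T(\omega_0,I,h))\le(h|I|^{1-p_0})^\kappa ,
\end{equation}
and it implies $\mu(\Omega)\lesssim1$. Write $f=\sum_\lambda P_\lambda f$, with $\lambda=1,2,4,\dots$, for the inhomogeneous Littlewood--Paley decomposition in the second variable.

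\subsection{Diagonal frequency decay}

\begin{lemma}\label{lem:decay}
There are $r<\infty$ and $\sigma>0$ such that
$\|\A P_\lambda f\|_{L^r(\mu)}\lesssim\lambda^{-\sigma}\|f\|_r$.
\end{lemma}

\begin{proof}
We may assume $\lambda\ge2$. First consider polynomials. Let $\Gamma(v)=(1,v,\dots,v^D)$ and $r=D(D+1)$, and put
\[
 Bg(c)=\int_0^1g(v,c\cdot\Gamma(v))\,dv,\qquad c\in\R^{D+1},
\]
where $g$ has frequency of size $\lambda$ in its second variable. Let $\chi$ be a Schwartz function with compact Fourier support. Then
\begin{equation}\label{eq:smoothing}
 \|\chi Bg\|_r^r\lesssim\lambda^{-D+\eps}\|g\|_{L^r([0,1]\times\R)}^r .
\end{equation}
This is the polynomial case of the local smoothing estimate in~\cite[Section 2]{CCGSYZ}. We recall its proof.

Partition $[0,1]$ into intervals $I$ of length comparable to $1/L$. Suppose that, on the Fourier support of $G_I$, the first $j+1$ coordinates lie within $O(L^{-j})$ of $\{\xi(1,v,\dots,v^j):|\xi|\sim1,\ v\in I\}$. The conic form~\cite[Section 7.4]{BGHS} of the decoupling theorem of~\cite{BDG}, with H\"older's inequality, gives
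\[
 \Big\|\sum_IG_I\Big\|_r^r\lesssim_{\eps'}L^{r-1-j(j+1)/2+\eps'}\sum_I\|G_I\|_r^r,
 \qquad r\ge j(j+1).
\]
Let $B_Ig$ be the part of $Bg$ with $v\in I$. The Fourier support of $\chi B_Ig$ is within $O(1)$ of $\{\xi\Gamma(v):|\xi|\sim\lambda,\ v\in I\}$. Put $\rho_{D+1}=1$ and $\rho_j=\lambda^{-1/j}$ for $j\le D$. For $j=D,\dots,1$, rescale each interval of length $\rho_{j+1}$ to $[0,1]$ and decouple with $L_j=\rho_{j+1}/\rho_j$. This is allowed because $\lambda^{-1}\rho_{j+1}^{-j}=L_j^{-j}$. We have $\prod L_j=\lambda$ and $\prod L_j^{j(j+1)/2}=\lambda^D$. When $|I|\sim1/\lambda$, H\"older's inequality gives $\|\chi B_Ig\|_r^r\lesssim\lambda^{1-r}\|g\|^r_{L^r(I\times\R)}$. This proves \eqref{eq:smoothing}.

The function $\chi Bg$ has frequency $O(\lambda)$. Hence, for a measure $\nu$ on a fixed ball,
\begin{equation}\label{eq:polymeasure}
 \int|Bg|^r\,d\nu\lesssim\lambda^{1+\eps}\sup_c\nu(B(c,\lambda^{-1}))\,\|g\|^r_{L^r([0,1]\times\R)} .
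\end{equation}

Now divide $\Omega\times[0,1]$ into cubes $\Omega_0\times I_0$ of side $\rho\sim\lambda^{-\eps}$. On each cube replace $\phi_\omega(u)$ by its Taylor polynomial of degree $D\ge2/\eps$. The curves move by $O(\lambda^{-2})$, so Bernstein's inequality shows that $\A P_\lambda f$ changes by $O(\lambda^{-1/2}\|f\|_r)$. Rescale $I_0$ to $[0,1]$, and let $\nu$ be the image of $\mu|_{\Omega_0}$ in the coefficient space. It is supported in a fixed ball. By \eqref{eq:plankmass}, balls of radius $1/\lambda$ have mass $O(\lambda^{-\kappa}\rho^{-q_0})$. Apply Jensen's inequality to the sum over $I_0$, use \eqref{eq:polymeasure}, and sum over the cubes. The $r$th power of the norm of the main term is at most
\[
 C\lambda^{1-\kappa+(1+N+q_0)\eps}\|f\|_r^r .
\]
The exponent is negative for small $\eps$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\delta=1/\lambda$ and
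\[
 F(u,y)=\sup_{|y'-y|\le C\delta}|P_\lambda f(u,y')| .
\]
Then $\|F\|_{p_0}\lesssim\|f\|_{p_0}$. Let $F^\sharp$ be obtained by averaging $F$ over dyadic $\delta$-squares. The curves have bounded slope, so $|\A P_\lambda f|\le\A F^\sharp$ when $C$ is large. Thus \eqref{eq:scale} gives
\[
 \|\A P_\lambda f\|_{L^{q_0}(\mu)}\lesssim\lambda^\eps\|f\|_{p_0}
 \qquad\text{for every }\eps>0 .
\]
Interpolation with Lemma~\ref{lem:decay} gives summable bounds at exponents arbitrarily close to $(p_0,q_0)$. Since $\mu(\Omega)\lesssim1$ and the curves lie in a bounded set, H\"older's inequality gives the stated range.\qed

\section{Two-ends reduction and proof of the single-scale estimate}\label{sec:reduction}
We assume Theorem~\ref{thm:twoends} and prove \eqref{eq:scale}.

\subsection{Cinematic pieces}
Let $\mathcal P_D$ be the space of real polynomials of degree at most $D$, where $D\ge k$, with a Euclidean norm.

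\begin{lemma}\label{lem:pieces}
Let $Z\subset\mathcal P_D$ be the image of a cube in $\R^N$ under a polynomial map of degree at most $D$, and let $\sigma\in(0,1)$ be dyadic. Then $Z$ is a union of $O_{D,\sigma}(1)$ sets $Z'$ with the following property. For all but $O_D(1)$ dyadic intervals $J\subset[0,1]$ of length $\sigma$,
\[
 \|\phi-\psi\|\lesssim_{D,\sigma}\inf_{u\in J}\max_{j\le k}
 |\phi^{(j)}(u)-\psi^{(j)}(u)|,\qquad\phi,\psi\in Z' .
\]
\end{lemma}

\begin{proof}
Let $V\subset\mathcal P_D$ be an $N$-dimensional subspace. The Wronskian of an orthonormal basis of $V$ is a nonzero polynomial of degree at most $ND$. By compactness, its norm is bounded below uniformly in $V$. Discard the intervals $J$ within distance $\sigma$ of its complex roots. On the others, Cramer's rule gives
\begin{equation}\label{eq:linearjet}
 \|g\|\le C_{D,\sigma}\max_{j\le k}|g^{(j)}(u)|,\qquad g\in V,\ u\in J .
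\end{equation}

By cell decomposition, $Z$ is a union of $O_D(1)$ semialgebraic $C^1$ manifolds of dimension at most $N$. In each of them, consider the set of points at which all unit tangent vectors are within $\zeta$ of $V$. Letting $V$ run through a finite net, we cover $Z$ by $O_{D,\zeta}(1)$ such sets. They belong to one semialgebraic family, whose parameters are $V$, $\zeta$, and the coefficients of the map.

We use the theorem of Kurdyka--Parusi\'nski~\cite{KP}: every member of a semialgebraic family is a union of at most $M$ sets, in each of which any two points are joined by a piecewise $C^1$ arc of length at most $M$ times their distance. Here $M$ depends only on the family, hence only on $D$. Let $Z'$ be one of these sets. Integrating the tangent vector along an arc shows that $\phi-\psi$ is within $M\zeta\|\phi-\psi\|$ of $V$ for $\phi,\psi\in Z'$. The conclusion follows from \eqref{eq:linearjet} when $\zeta=\zeta(D,\sigma)$ is small.
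\end{proof}

\subsection{Proof of \eqref{eq:scale}}
Normalize $[\mu]^\delta_{p,q}=1$, so that $\mu(\Omega)\lesssim1$. We may assume $f\ge0$ and $\sup f=1$. Then $\|f\|_p\ge\delta^2$, so values below $\delta^2$ are negligible. After dyadic decomposition of the input and the output, it suffices to prove
\begin{equation}\label{eq:restricted}
 |E|\gtrsim\delta^{C\eps}\alpha^p\mu(F)^{p/q},
 \qquad F=\{\A\mathbf1_E\ge\alpha\},
\end{equation}
for unions $E$ of dyadic $\delta$-squares. Let $\nu=\mu|_F/\mu(F)$ and $K=\mu(F)^{-p/q}$. Since $\nu(T)\le\nu(T)^{p/q}$,
\begin{equation}\label{eq:nu}
 \nu(T(\omega_0,I,h))\lesssim Kh|I|^{1-p},\qquad |I|,h\ge\delta .
\end{equation}
Move the mass in each $\delta$-cube of $\Omega$ to one point of $F$ in that cube. This preserves \eqref{eq:nu} and makes $\nu$ finitely supported.

\subsubsection*{Polynomial approximation}
Let $Y_\omega$ be the union of the dyadic $\delta$-intervals over which the graph of $\phi_\omega$ meets $E$. Divide $\Omega\times[0,1]$ into dyadic cubes of side comparable to $\delta^\eps$. For some cube $\Omega_0\times I_0$, the set $F_0$ of $\omega\in\Omega_0$ with $|Y_\omega\cap I_0|\ge|I_0|\alpha$ satisfies $\nu(F_0)\gtrsim\delta^{C\eps}$. Replace $Y_\omega$ by $Y_\omega\cap I_0$. On this cube, replace $\phi_\omega(u)$ by its Taylor polynomial in $(\omega,u)$ of degree $D\ge\max\{k,1/\eps\}$. The error is $O(\delta)$, so \eqref{eq:nu} persists for $I\subset I_0$. After enlarging $E$ by $O(\delta)$, it contains the new graphs over $Y_\omega$.

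\subsubsection*{The two-ends intervals}
For $\omega\in F_0$, choose a dyadic interval $I_\omega\subset I_0$ maximizing $|Y_\omega\cap I|/|I|^\eps$. Then $|I_\omega|\ge\delta$, $|Y_\omega\cap I_\omega|\gtrsim\delta^{2\eps}\alpha$, and
\begin{equation}\label{eq:ends}
 |Y_\omega\cap J|\lesssim(|J|/|I_\omega|)^\eps|Y_\omega\cap I_\omega|,\qquad J\subset I_\omega .
\end{equation}
Fix $I$, let $\rho=|I|$ and $F_I=\{\omega\in F_0:I_\omega=I\}$, and rescale $I$ to $[0,1]$. The resulting polynomials are bounded and lie in a set $Z$ as in Lemma~\ref{lem:pieces}. By \eqref{eq:ends}, we can choose $\sigma=\sigma(\eps)$ so that the exceptional intervals of any piece carry at most half of each rescaled set $Y_\omega\cap I$. A fixed proportion of $F_I$, measured by $\nu$, therefore shares one piece $Z'$ and one nonexceptional interval $J$ carrying a fixed proportion of this set.

Rescale $J$ to $[0,1]$. By \eqref{eq:nu}, Theorem~\ref{thm:twoends} applies with $C_0=O(1)$, $\eta=\eps$, ball constant $O(K\rho^{1-p})$, and density $c\,\delta^{2\eps}\alpha/\rho\le1$. Since $p\ge1+k/2$, we obtain
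\[
 \rho^{-1}|E\cap(I\times\R)|\gtrsim\delta^{C\eps}
 (\alpha/\rho)^p\,\frac{\nu(F_I)}{K\rho^{1-p}} .
\]
The powers of $\rho$ cancel. The dyadic intervals $I$ overlap $O(\log(1/\delta))$ times, so summing over them proves \eqref{eq:restricted}.\qed

\section{A local entropy estimate}\label{sec:local}
Suppose that Theorem~\ref{thm:twoends} fails. Normalize $\mu(\F)=1$, so that $K\gtrsim1$. Since $|E|\ge\delta^2$, there is a sequence of examples with $\delta\to0$ and
\begin{equation}\label{eq:counter}
 |E|\le\delta^\eps\alpha^{1+k/2}K^{-1}.
\end{equation}
We pass to subsequences freely, and assume $K=\delta^{-\kappa+o(1)}$ with $\kappa\ge0$. In this section we attach an entropy function to the sequence and find its local structure.

\subsection{Jets at anisotropic scales}
Choose $\phi$ with law $\mu$, and then $u$ uniformly in $Y_\phi$. For $b\ge0$, let $u_b$ be the left endpoint of the dyadic interval containing $u$ whose length lies in $(\delta^b/2,\delta^b]$. For $a=(a_0,\dots,a_k)\in\R^{k+1}$, the differences $a_j-a_{j+1}$ are the \emph{gaps} of $a$. The pair $(a,b)$ is \emph{admissible} if all gaps lie in $[0,b]$. In that case put
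\[
 Q(a,b)=\Bigl(u_b,\ \bigl(\lfloor\delta^{-a_j}\phi^{(j)}(u_b)\rfloor\bigr)_{0\le j\le k}\Bigr).
\]

Let $g$ be a difference of two members of $\F$, and suppose that $|g^{(j)}(z)|\lesssim\delta^{a_j}$ for $j\le k$ at some point $z$. By \eqref{eq:cinematic} and Taylor's formula,
\begin{equation}\label{eq:taylor}
 \|g\|_{C^{k+1}}\lesssim\delta^{a_k},\qquad
 |g^{(j)}(z')|\lesssim\delta^{a_j}\quad(j\le k,\ |z'-z|\le\delta^b).
\end{equation}
Say that one random variable \emph{refines} another if it determines it up to $O(1)$ possibilities. Write $\simeq$ if each refines the other. By \eqref{eq:taylor},
\begin{equation}\label{eq:join}
\begin{gathered}
 (Q(a,b),u_{b'})\simeq Q(a,b')\quad(b'\ge b),\\
 (Q(a,b),Q(a',b'))\simeq Q(a\vee a',b\vee b'),
\end{gathered}
\end{equation}
where $\vee$ is the coordinatewise maximum. If $a\le a'$ and $b\le b'$, each value of $Q(a,b)$ is compatible with $O(\delta^{-|a'-a|_1-(b'-b)})$ values of $Q(a',b')$.

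\subsubsection*{Limiting entropies}
We write $\HH$ and $\II$ for the limits of Shannon entropy and mutual information divided by $\log(1/\delta)$. They obey the chain rule, conditioning decreases $\HH$, and they do not distinguish variables related by $\simeq$. Call a variable $V$ \emph{flat} if, with probability $1-o(1)$, it takes a value of probability $\delta^{\HH(V)+o(1)}$.

Given finitely many admissible pairs, dyadic pigeonholing yields an event of probability at least $(\log(1/\delta))^{-C}$ on which the probability of the value of each $Q(a,b)$ is constant up to a factor $2$. Conditioning on this event makes these variables flat. Let the finite list exhaust the rational admissible pairs sufficiently slowly. The event then has probability $\delta^{o(1)}$, and we condition on it from now on. By the count following \eqref{eq:join}, every $Q(a,b)$ is flat, and $\HH(Q(a,b))$ is a Lipschitz function of $(a,b)$.

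Define
\[
 S(b)=\HH(u_b\mid\phi),\qquad\J(a,b)=\HH(Q(a,b))-S(b)=\II(\phi;Q(a,b)).
\]
The function $S$ is nondecreasing and $1$-Lipschitz, with $S(0)=0$. The function $\J$ is nonnegative, Lipschitz, and nondecreasing in $a$ and in $b$. Our conditioning increased the law of $\phi$ by a factor at most $\delta^{-o(1)}$. With probability $1-o(1)$, the same is true of the law of $u$ given $\phi$. The hypotheses of Theorem~\ref{thm:twoends} therefore give
\begin{equation}\label{eq:data}
\begin{gathered}
 S(b)\ge\eta b\quad(0\le b\le1),\qquad\alpha\le\delta^{1-S(1)-o(1)},\\
 \J((c,\dots,c),0)\ge c-\kappa\quad(c\le1).
\end{gathered}
\end{equation}

\subsection{Two preliminary lemmas}
A nonempty collection of dyadic $\varrho$-cubes is a $(\varrho,t,C)$-set if each ball of radius $r\ge\varrho$ meets at most a proportion $Cr^t$ of them. Dyadic tubes are identified with squares in the slope--intercept plane. We use the following theorem~\cite[Theorem 4.1]{RW}; its regular case is due to Orponen--Shmerkin~\cite{OS}.

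\begin{theorem}[Ren--Wang]\label{thm:RW}
For $s\in(0,1]$, $t\in(0,2]$, and $\zeta>0$ there is $\zeta'>0$ such that the following holds for small dyadic $\varrho$. Let $\mathcal P$ be a $(\varrho,t,\varrho^{-\zeta'})$-set of squares in $[0,1)^2$. For each $z\in\mathcal P$, let $\mathcal T(z)$ be a $(\varrho,s,\varrho^{-\zeta'})$-set of dyadic tubes meeting $z$, with $\#\mathcal T(z)\sim M$. Then
\[
 \#\bigcup_z\mathcal T(z)\gtrsim\varrho^{-\min\{t,(s+t)/2,1\}+\zeta}M .
\]
\end{theorem}

We need it in the language of entropy.

\begin{lemma}\label{lem:RW}
For $s,t,\zeta$ as above there is $\zeta''>0$ with the following property. Let $\tau>0$, and let $V$, $Z=(X,Y)\in[0,1)^2$, and $\theta\in[0,1)$ be random variables, with $V$ finitely valued. Let a subscript $y\in[0,1]$ denote dyadic discretization at scale $\delta^{\tau y}$, and put $\Lambda=(\theta_1,(X+\theta Y)_1)$. Suppose that, for all $y$, the variables $(V,Z_y)$, $(V,Z_1,\theta_y)$, and $(V,\Lambda)$ are flat, and
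\[
 \HH(Z_y\mid V)\ge\tau(ty-\zeta''),\qquad
 \HH(\theta_y\mid V,Z_1)\ge\tau(sy-\zeta'').
\]
Then
\[
 \HH(\Lambda\mid V)-\HH(\theta_1\mid V,Z_1)\ge\tau\bigl(\min\{t,(s+t)/2,1\}-\zeta\bigr).
\]
\end{lemma}

\begin{proof}
Let $\varrho\sim\delta^\tau$, and restrict $y$ to a finite $\zeta''$-net containing $0$ and $1$. Call an outcome typical if each of the listed variables takes a value with the probability prescribed by flatness. Condition on a value of $V$ for which typical outcomes have probability at least $3/4$. Let $\mathcal P$ consist of the values of $Z_1$ given which they have probability at least $1/2$. Then $\mathcal P$ has probability at least $1/2$. Its squares have equal probabilities up to $\delta^{o(1)}$, and their ancestors at scale $\varrho^y$ have probability $\delta^{\HH(Z_y\mid V)+o(1)}$. Hence $\mathcal P$ is a $(\varrho,t,\varrho^{-4\zeta''})$-set.

Each outcome determines the level line of $(X',Y')\mapsto X'+\theta Y'$ through $Z$. Let $\mathcal T(z)$ consist of the dyadic tubes of these lines, over the typical outcomes with $Z_1=z$. In the same way, $\mathcal T(z)$ is a $(\varrho,s,\varrho^{-4\zeta''})$-set with $\delta^{-\HH(\theta_1\mid V,Z_1)+o(1)}$ elements. Since $\Lambda$ refines the tube, there are at most $\delta^{-\HH(\Lambda\mid V)-o(1)}$ tubes in all. Pigeonhole $\#\mathcal T(z)$ and apply Theorem~\ref{thm:RW}, taking $\zeta''=\zeta'/5$.
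\end{proof}

The next lemma is a classical fact about interval functions.

\begin{lemma}\label{lem:interval}
Suppose $0\le f(r,r')\le C(r'-r)$ and $f(r,r'')\le f(r,r')+f(r',r'')$ whenever $r\le r'\le r''$ lie in an open interval. Then there is a bounded measurable $F$ with $f(r,r')\le\int_r^{r'}F$ such that, for almost every $r$ and all $0\le y\le y'$,
\[
 f(r+\tau y,r+\tau y')=\tau(y'-y)F(r)+o(\tau)\qquad(\tau\downarrow0).
\]
\end{lemma}

\begin{proof}
The supremum of the sums of $f$ over partitions of $[r,r']$ is additive and Lipschitz, so it equals $\int_r^{r'}F$ for some $F$. The difference $e(r,r')=\int_r^{r'}F-f(r,r')$ is nonnegative and superadditive. Its sums over partitions of a compact interval can be made arbitrarily small. By Vitali's covering theorem, the set in that interval where $\limsup_{\tau\downarrow0}e(r,r+\tau)/\tau>\zeta$ has outer measure at most $\zeta^{-1}$ times any such sum. Thus $e(r,r+\tau)=o(\tau)$ almost everywhere. Since $e$ increases with the interval, the conclusion holds at every such $r$ that is a Lebesgue point of $F$.
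\end{proof}

\subsection{The local rates}
Let $e_0,\dots,e_k$ be the standard basis and put $v_j=e_0+\dots+e_{j-1}$, with $v_0=0$. Fix $b\in(0,1)$ at which $s=S'(b)$ exists and is positive. Fix $1\le m\le k$ and numbers $a_{m+1},\dots,a_k$. Let $r$ range over an open interval on which
\[
 a(r)=(r+mb,\dots,r+b,\ r,\ a_{m+1},\dots,a_k)
\]
forms an admissible pair with $b$. Put $B_r=Q(a(r),b)$ and
\[
 f_j(r,r+w)=\HH\bigl(B_{r+w}\mid Q(a(r)+wv_j,b+w)\bigr),\qquad0\le j\le m+1 .
\]

\begin{proposition}\label{prop:local}
There are measurable functions $t_0,\dots,t_m$ of $r$, with values in $[0,1]$, having the following properties.
\begin{enumerate}
\item[(a)] For $r\le r'$,
\[
 \HH(B_{r'}\mid B_r)=\int_r^{r'}(t_0+\dots+t_m),\qquad
 f_j(r,r')\le\int_r^{r'}(t_j+\dots+t_m).
\]
\item[(b)] For almost every $r$, as $\tau\downarrow0$,
\[
 \J(a(r)+\tau x,b+\tau y)-\J(a(r),b+\tau y)=\tau\sum_{j\le m}t_j(r)x_j+o(\tau)
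\]
whenever $x=(x_0,\dots,x_m,0,\dots,0)$, $x_m\ge0$, and $0\le x_j-x_{j+1}\le y$ for $j<m$.
\item[(c)] For almost every $r$ and each $j<m$,
\[
 t_{j+1}>0\quad\Longrightarrow\quad t_j\ge\min\{1,t_{j+1}+s\}.
\]
In particular $t_0\ge\dots\ge t_m$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: local independence.}
For rational $b'>b$, the function $r\mapsto\II(B_r;u_{b'}\mid u_b)$ is Lipschitz, nondecreasing, and bounded by $b'-b$. Its increments are $\II(B_{r'};u_{b'}\mid B_r)$. Its derivative has integral at most $b'-b$, so the infimum of these derivatives over $b'$ vanishes almost everywhere. Hence, for almost every $r$ and every $L$,
\[
 \II(B_{r+\tau L};u_{b+\tau L}\mid B_r)=o(\tau).
\]
Let $Q=Q(a',b')$ and $Q'=Q(a'',b')$, where $a(r)\le a'\le a''\le a(r+\tau L)$ and $b\le b'\le b+\tau L$. The chain rule gives
\begin{equation}\label{eq:independent}
 \HH(Q'\mid Q)-\HH(Q'\mid Q,u_{b+\tau L})=\II(Q';u_{b+\tau L}\mid Q)=o(\tau).
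\end{equation}

\emph{Step 2: linearity.}
The functions $f_j$ are subadditive. Indeed, let $w=w_1+w_2$ and $Q=Q(a(r)+wv_j,b+w)$. Then
\[
 f_j(r,r+w)=\HH(B_{r+w_1}\mid Q)+\HH(B_{r+w}\mid B_{r+w_1},Q).
\]
By \eqref{eq:join}, $Q$ refines $Q(a(r)+w_1v_j,b+w_1)$, and $(B_{r+w_1},Q)$ refines $Q(a(r+w_1)+w_2v_j,b+w_2)$. Thus Lemma~\ref{lem:interval} applies and gives functions $F_j$, with $F_{m+1}=0$. Put $t_j=F_j-F_{j+1}$. By Step 1, $F_0$ is the derivative of $\HH(B_r)$. This proves (a).

Fix $r$ at which Step 1 and Lemma~\ref{lem:interval} apply. For a large fixed $L$, let
\[
 h(x)=\tau^{-1}\HH\bigl(Q(a(r)+\tau x,b+\tau L)\mid Q(a(r),b+\tau L)\bigr).
\]
By \eqref{eq:independent} and Lemma~\ref{lem:interval},
\begin{equation}\label{eq:onestep}
 h(zv_{m+1}+wv_j)=zF_0+w(F_0-F_j)+o(1),\qquad z,w\ge0 .
\end{equation}
Suppose that the first $j$ entries of a nonincreasing $x$ equal $z$, so that $zv_j\le x\le zv_{m+1}$. Condition $Q(a(r)+\tau(z+w)v_j,b+\tau L)$ on the variables corresponding to these three vectors. This gives
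\begin{align*}
 h(zv_{m+1}+wv_j)-h(zv_{m+1})&\le h(x+wv_j)-h(x)\\
 &\le h((z+w)v_j)-h(zv_j).
\end{align*}
By \eqref{eq:onestep}, both outer terms equal $w(t_0+\dots+t_{j-1})+o(1)$. Every $x$ in (b) is reached from $0$ by such moves with $j=m+1,m,\dots,1$. Therefore $h(x)=\sum t_jx_j+o(1)$, and (b) follows from \eqref{eq:independent}. Also $t_j\in[0,1]$, since $0\le h(v_{j+1})-h(v_j)\le1$.

\emph{Step 3: a planar projection.}
Fix $j<m$ with $t_{j+1}>0$, and write $a=a(r)$. Let
\[
 x=v_j+v_{j+1}=(2,\dots,2,1,0,\dots,0),\qquad V=Q(a+\tau x,b+\tau).
\]
Put $\bar u=u_{b+\tau}$ and $\theta=\delta^{-b-\tau}(u-\bar u)$. Let $X$ and $Y$ be the fractional parts of $\delta^{-a_j-\tau}\phi^{(j)}(\bar u)$ and $\delta^{-a_{j+1}}\phi^{(j+1)}(\bar u)$. In the notation of Lemma~\ref{lem:RW},
\begin{align*}
 (V,Z_y)&\simeq Q(a+\tau(x+ye_j+ye_{j+1}),\,b+\tau),\\
 (V,Z_1,\theta_y)&\simeq Q(a+\tau(x+e_j+e_{j+1}),\,b+\tau+\tau y),\\
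 (V,\Lambda)&\simeq Q(a+\tau(x+e_j),\,b+2\tau).
\end{align*}
All these pairs are admissible, so the variables are flat. Only the last relation needs comment. Let $g$ be the difference of two curves with the same value of $V$, and let $\Delta X,\Delta Y$ be the corresponding differences. By \eqref{eq:taylor}, $|g^{(j+2)}|\lesssim\delta^{a_j-2b}$ between $\bar u$ and $u$; this includes the case $j+1=k$. Since $a_{j+1}+b=a_j$, Taylor's formula gives
\[
 g^{(j)}(u)=\delta^{a_j+\tau}(\Delta X+\theta\Delta Y)+O(\delta^{a_j+2\tau}).
\]
Replacing $u$ by $u_{b+2\tau}$ produces an error of the same size. This proves the relation.

By (b), $\HH(Z_y\mid V)=\tau ty+o(\tau)$, where $t=t_j+t_{j+1}$. Since $(V,Z_1)$ is a function of $(\phi,\bar u)$,
\[
 \HH(\theta_y\mid V,Z_1)\ge S(b+\tau+\tau y)-S(b+\tau)=\tau sy+o(\tau).
\]
Both errors are uniform in $y$ by Lipschitz continuity. Finally, (b) and \eqref{eq:independent} give
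\[
 \HH(\Lambda\mid V)-\HH(\theta_1\mid V,Z_1)
 =\HH(\Lambda\mid V,\theta_1)+\II(\theta_1;Z_1\mid V)=\tau t_j+o(\tau).
\]
Apply Lemma~\ref{lem:RW} for small $\tau$, and let $\zeta\to0$. We obtain
\[
 t_j\ge\min\{t_j+t_{j+1},\ (s+t_j+t_{j+1})/2,\ 1\},
\]
which is (c).
\end{proof}

\section{Proof of the two-ends inequality}\label{sec:twoends}
The vector $\ell(b,c)=(c,c-b,\dots,c-kb)$ describes curvilinear rectangles of length $\delta^b$ and height $\delta^c$. Define
\[
 \Psi(b)=\min_{c\le1}\bigl(\J(\ell(b,c),b)-c\bigr),\qquad0\le b\le1 .
\]
This function is Lipschitz, and $\Psi(0)\ge-\kappa$ by \eqref{eq:data}. We bound its decrease in two ways. The first bound is used on intervals where $S$ is constant.

\subsection{Crossing an interval of scales}

\begin{lemma}\label{lem:cross}
If $0<b<b+w\le1$ and $S'(b)>0$, then
\[
 \Psi(b+w)\ge\Psi(b)-kw/2 .
\]
\end{lemma}

\begin{proof}
Fix $c\le1$. Put $Q=Q(\ell(b+w,c),b+w)$ and $V_j=Q(\ell(b,c-jw),b)$ for $0\le j\le k$. Then $Q$ refines $V_k$, and $(V_j,Q)$ refines $Q(\ell(b,c-jw)+wv_j,b+w)$. Apply Proposition~\ref{prop:local} with $m=k$. Its rates are nonincreasing, so part (a) gives
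\begin{align*}
 \HH(V_0\mid Q)&=\sum_{j=1}^k\HH(V_{j-1}\mid V_j,Q)
 \le\sum_{j=1}^k\frac{k+1-j}{k+1}\,\HH(V_{j-1}\mid V_j)\\
 &=\HH(V_0)-\frac1{k+1}\sum_{j=0}^k\HH(V_j).
\end{align*}
On the other hand, $\HH(V_0,Q)\ge\HH(V_0)+S(b+w)-S(b)$. Subtracting, we find
\[
 \J(\ell(b+w,c),b+w)\ge\frac1{k+1}\sum_{j=0}^k\J(\ell(b,c-jw),b)
 \ge\Psi(b)+c-\frac{kw}2 .\qedhere
\]
\end{proof}

\subsection{Descent from a minimizer}

\begin{lemma}\label{lem:descent}
Let $0<b_1<b_2<1$ and $0<s<1$. Let $\beta(b)$ be the measure of the set in $[b_1,b]$ where $S'<s$. Then
\[
 \Psi(b_2)\ge\Psi(b_1)-\frac k2(1-s)(b_2-b_1)-k\beta(b_2).
\]
\end{lemma}

\begin{proof}
Put $\lambda=(1-s)/(k+1)$, $\lambda_0=\lambda+s$, and $\lambda_1=\dots=\lambda_k=\lambda$. Then $\sum\lambda_j=1$ and $\sum j\lambda_j=k(1-s)/2$. Let $\mathcal C$ be the set of vectors $a$ with $a_0\le1$ whose gaps $g_j=a_j-a_{j+1}$ satisfy
\[
 b_2\ge g_0\ge g_1\ge\dots\ge g_{k-1}\ge b_1 .
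\]
On $\mathcal C$ define
\[
 G(a)=\J(a,g_0)-\sum_{j=0}^k\lambda_j(a_j+jb_1)+k\beta(g_0).
\]
For $c\le1$ we have $G(\ell(b_1,c))\ge\Psi(b_1)$ and
\[
 G(\ell(b_2,c))=\J(\ell(b_2,c),b_2)-c+\frac k2(1-s)(b_2-b_1)+k\beta(b_2).
\]
It therefore suffices to show that $G$ attains its minimum at a point with $g_0=b_1$.

The function $G$ is continuous and tends to infinity as $a_0\to-\infty$. Among its minimizers choose $a$ with the least first gap $b_*$, and suppose $b_*>b_1$. Set $g_k=b_1$, and let $m\ge1$ be the first index with $g_m<b_*$.

\emph{Step 1: a positive rate.}
For small $z>0$, the vector $a+ze_m$ lies in $\mathcal C$ and has first gap at most $b_*$. Both $\J$ and $\beta$ are nondecreasing in $b$, so minimality gives
\[
 \J(a+ze_m,b_*)-\J(a,b_*)\ge\lambda z .
\]
Let $Q_r=Q(a+(r-a_m)e_m,b_*)$. It follows that
\[
 R=\Bigl\{r\in(a_m,a_m+z):\frac d{dr}\HH(Q_r)\ge\lambda\Bigr\}
\]
has positive measure.

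\emph{Step 2: persistence of the rate.}
For $r\in(a_m,a_m+z)$ and $b\in(g_m+z,b_*-z)$, put
\[
 a(b,r)=(r+mb,\dots,r+b,\ r,\ a_{m+1},\dots,a_k)\in\mathcal C .
\]
Its entries with index $j<m$ are strictly less than $a_j$. Hence $Q_r$ refines $Q(a(b,r)+\tau v_m,b+\tau)$ for small $\tau$, while
\[
 \bigl(Q_r,\ Q(a(b,r+\tau),b)\bigr)\simeq Q_{r+\tau}.
\]
Fix $b$ with $S'(b)\ge s$, and apply Proposition~\ref{prop:local} to $r\mapsto a(b,r)$. Since conditioning decreases entropy, for almost every $r\in R$ we have
\[
 \tau t_m+o(\tau)=f_m(r,r+\tau)\ge\HH(Q_{r+\tau}\mid Q_r)\ge\lambda\tau+o(\tau).
\]
Thus $t_m\ge\lambda>0$. Part (c) now gives $t_j\ge\lambda+s\ge\lambda_j$ for every $j<m$.

\emph{Step 3: descent.}
Use part (b) with $x=(m,m-1,\dots,1,0,\dots,0)$ and $y=1$. For $b$ and $r$ as in Step 2,
\begin{align*}
 \J(a(b+\tau,r),b+\tau)-\J(a(b,r),b)
 &\ge\tau\sum_{j<m}(m-j)t_j+o(\tau)\\
 &\ge\tau\sum_{j<m}(m-j)\lambda_j+o(\tau).
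\end{align*}
Therefore $\partial_bG(a(b,r))\ge0$ wherever this derivative exists. The same inequality holds for almost every $b$ with $S'(b)<s$. Indeed, there $\beta'=1$, while $\J$ is nondecreasing and $\sum_{j<m}(m-j)\lambda_j\le k$.

By Fubini's theorem, for some $r\in R$ the Lipschitz function $b\mapsto G(a(b,r))$ is nondecreasing on $(g_m+z,b_*-z)$. Letting $z\to0$ gives $G(a(g_m,a_m))\le G(a)$. But $a(g_m,a_m)\in\mathcal C$ has first gap $g_m<b_*$. This contradicts the choice of $a$.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:twoends}}
Let $\Sigma$ be the closure of $\{b\in(0,1):S'(b)>0\}$. It contains $0$, because $S(b)\ge\eta b$. By continuity, the conclusion of Lemma~\ref{lem:cross} holds for every $b\in\Sigma$. We claim that
\[
 \Psi'(b)\ge-\frac k2(1-S'(b))\qquad\text{for almost every }b\in\Sigma .
\]
Where $S'(b)=0$, this follows from Lemma~\ref{lem:cross}. Almost every other $b$ is a density point of $\{S'\ge s\}$ for each rational $s<S'(b)$, and there it follows from Lemma~\ref{lem:descent}.

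On each component of $[0,1]\setminus\Sigma$, the function $S$ is constant, and $\Psi$ decreases by at most $k/2$ times the length. Adding all contributions gives
\[
 \Psi(1)\ge-\kappa-\frac k2(1-S(1)).
\]
Since $\ell(1,1)=(1,0,-1,\dots)$, the $\delta$-square containing $(u,\phi(u))$ refines $Q(\ell(1,1),1)$. This variable thus takes $O(\delta^{-2}|E|)$ values, and its entropy is at least $1+\Psi(1)+S(1)$. Together with \eqref{eq:data}, this yields
\[
 |E|\ge\delta^{\kappa+(1+k/2)(1-S(1))+o(1)}\ge\delta^{o(1)}K^{-1}\alpha^{1+k/2}.
\]
This contradicts \eqref{eq:counter}. Theorem~\ref{thm:twoends}, the estimate \eqref{eq:scale}, and Theorem~\ref{thm:main} are proved.\qed

\section{Necessary conditions}\label{sec:necessary}

\subsection{Sharpness of the threshold}
Let $1<p<1+k/2$ and $\phi_\omega(u)=\sum_{j=0}^k\omega_ju^j$. We construct a measure whose best Knapp example can be repeated at $n$ places along every curve.

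\subsubsection*{Step 1: the measure}
Let $n$ be a large power of $2$ and $M$ a large fixed integer. Put $A=n^M$, $\rho=A^{-N}$, and $\delta=\rho^k$. For $0\le j\le k$, let $A_j=An^{-j}$ and
\[
 C_j=\Bigl\{\sum_{l=0}^{k-1}\rho^lc_l:\ c_l\in A_j^{-1}\mathbb Z\cap[0,1)\Bigr\}.
\]
Let $\mu$ be the uniform probability measure on $C_0\times\dots\times C_k$. Define
\[
 N_j(r)=A_j^{\,l}\min\{A_j,\rho^l/r\}\qquad(\rho^{l+1}\le r\le\rho^l,\ 0\le l<k),
\]
and $N_j(r)=1$ for $r\ge1$. Then $C_j$ is covered by $O(N_j(r))$ intervals of length $r$, and each such interval contains a proportion $O(1/N_j(r))$ of $C_j$. Moreover,
\begin{equation}\label{eq:cantor}
 N_j(\rho^l)\le\rho^{-l/N}\quad(0\le l\le k),\qquad
 N_j(r)\ge n^{-k^2}r^{-1/N}\quad(r\ge\delta).
\end{equation}

\subsubsection*{Step 2: the testing constant}
On a plank with $|I|=w$, the $j$th Taylor coefficient at an endpoint of $I$ varies by $O(hw^{-j})$. This coefficient is $\omega_j$ plus a combination of $\omega_{j+1},\dots,\omega_k$. Choosing $\omega_k,\dots,\omega_0$ in turn, we obtain
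\[
 ([\mu]^\delta_{p,p})^p\lesssim K:=\max_{\delta\le w,h\le1}
 \frac{w^{p-1}}{h\prod_jN_j(hw^{-j})}.
\]
By \eqref{eq:cantor}, the choice $(w,h)=(\rho,\rho^k)$ gives $K\ge\rho^{p-1-k/2}$. When $w\ge1/n$, the quotient is at most $n^C$, with $C$ depending only on $k$. For large $M$, the maximum is therefore attained at a pair $(w,h)$ with $w<1/n$. Fix this pair.

\subsubsection*{Step 3: the test function}
Let $E$ be the union of the $\delta$-squares meeting the graphs of $\phi_\omega$, $\omega\in\operatorname{supp}\mu$, over the intervals $[i/n,i/n+w]$, $0\le i<n$. Then $\A\mathbf1_E\ge nw$ on $\operatorname{supp}\mu$.

For $j'\ge j$ we have $(i/n)^{j'-j}A_{j'}^{-1}\mathbb Z\subset A_j^{-1}\mathbb Z$. Hence the $j$th Taylor coefficient at $i/n$ has the form $\sum_l\rho^lc_l$ with bounded $c_l\in A_j^{-1}\mathbb Z$, and so lies in $O(1)$ translates of $C_j$. Consequently
\[
 |E|\lesssim nwh\prod_jN_j(hw^{-j})=nw^p/K ,
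\]
and
\[
 \|\A\mathbf1_E\|_{L^p(\mu)}^p\gtrsim n^{p-1}([\mu]^\delta_{p,p})^p|E| .
\]
Since $n$ is a fixed positive power of $1/\delta$, this completes the proof of Theorem~\ref{thm:scale}.\qed

\subsection{The condition \texorpdfstring{$p\ge d+1$}{p>=d+1}}\label{sec:dplus1}
Suppose that the Wronskian in Theorem~\ref{thm:maximal} is nonzero at $(x_0,t_0,u_0)$, which we may take to be an interior point. Let $\omega_0=(x_0,t_0)$. By the implicit function theorem, for each $x$ near $x_0$ there is $t$ such that $\phi_{(x,t)}-\phi_{\omega_0}$ vanishes to order $d$ at $u_0$. Thus $\pi T(\omega_0,I,C|I|^d)$ contains a fixed neighborhood of $x_0$ whenever $u_0\in I$. At a point of $\mathcal K$ we get $|I|\lesssim|I|^{(d+1)/p}$, and hence $p\ge d+1$.

\section{Maximal estimates}\label{sec:applications}

\subsection{Proof of Theorem~\ref{thm:maximal}}
Suppose $(d+3)/2<p\le q$ and $(1/p,1/q)\in\operatorname{int}\mathcal K_{\mathcal E}$. Choose $(1/p_0,1/q_0)\in\mathcal K_{\mathcal E}$ with $(d+3)/2\le p_0<p$ and $q<q_0<\infty$. For a Borel map $x\mapsto t(x)\in\mathcal E$, let $\mu$ be the image of Lebesgue measure under $x\mapsto(x,t(x))$. Then
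\[
 \mu(T)\le|\pi(T\cap(\R^2\times\mathcal E))|
\]
for every plank $T$, so $[\mu]_{p_0,q_0}$ is bounded independently of the map. Theorem~\ref{thm:main} bounds all linearizations of $\M_{\mathcal E}$ uniformly. This proves the second assertion. In the first, Section~\ref{sec:dplus1} shows that every interior point of $\mathcal K$ has $p>d+1\ge(d+3)/2$.\qed

\subsection{Planks in jet coordinates}
Suppose that, for some integer $n$, on a cube of parameters and an interval of $u$ we have
\begin{equation}\label{eq:immersion}
 |\omega-\omega'|\lesssim\max_{j\le n}|\phi_\omega^{(j)}(u)-\phi_{\omega'}^{(j)}(u)| .
\end{equation}
Let $\omega,\omega'$ lie in a plank of height $h$ over an interval $I\ni u_0$ of length $\rho$. For $g=\phi_\omega-\phi_{\omega'}$, Taylor's formula gives
\[
 \max_{j\le n}\rho^j|g^{(j)}(u_0)|\lesssim h+\rho^{n+1}|\omega-\omega'| .
\]
After shrinking $I$ by a constant factor, the last term is absorbed by \eqref{eq:immersion}. Thus
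\begin{equation}\label{eq:box}
 |g^{(j)}(u_0)|\lesssim r_j:=\min\{1,h\rho^{-j}\},\qquad j\le n .
\end{equation}

\subsection{Proof of Corollary~\ref{cor:cinematic}}
On small cubes, the $k$-jet at $u_0$ gives uniformly bi-Lipschitz coordinates. By \eqref{eq:box}, a plank $T$ lies in a box with sides $O(r_0),\dots,O(r_k)$. Covering the box by balls of radius $r_j$ gives
\[
 \mu(T)\lesssim r_j^\beta\prod_{i>j}(r_i/r_j).
\]
With $j=k$, this is at most $(h\rho^{-k})^\beta$. Next let $n$ be the integer with $n<\beta\le n+1$, and take $j=k-n$. Then
\[
 \mu(T)\lesssim r_j^{\beta-n}r_{j+1}^{\,n+1-\beta}\le h\rho^{\beta-N}.
\]
Take the geometric mean of these bounds, with a small weight on the first. We obtain $\mu(T)\lesssim(h\rho^{1-p_0})^{q_0/p_0}$, where $q_0>p_0$ and $p_0$ exceeds $N+1-\beta\ge(N+1)/2$ by an arbitrarily small amount. Theorem~\ref{thm:main} and the $L^\infty$ bound give the first assertion. The linearizations of $\M$ correspond to $\beta=2$.\qed

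\subsection{Proof of Theorem~\ref{thm:axis}}
By translation invariance and $p\le q$, it suffices to bound the operator with $(x,t)$ in a small cube and $\gamma$ replaced by a short arc. After interchanging the axes if necessary, the arc is a graph $(v,g(v))$ with $g''\ne0$, and
\[
 \phi_\omega(u)=x_2+t_2\,g\bigl((u-x_1)/t_1\bigr).
\]
The parameter derivatives of $\phi_\omega$ span $1,g',vg',g$, and the $t$ derivatives span $vg',g$. Up to nonvanishing factors, their Wronskians are $W$ and $W_0$.

\subsubsection*{Coordinates near a zero of $W$}
Fix $u_0$, and put $v=(u_0-x_1)/t_1$ and $c_j=\phi_\omega^{(j)}(u_0)$. Near a zero of $W$ we have $g'g''\ne0$. Since $c_j=t_2t_1^{-j}g^{(j)}(v)$ for $j\ge1$, the quantities $(c_0,c_1,c_2,v)$ are coordinates on the parameter space. In these coordinates, the Wronskian of the parameter derivatives at $u_0$ is $\partial_vc_3$. It is therefore a nonvanishing multiple of $W$ at $v$. Where it vanishes, the derivative of the Wronskian in $u$ equals $\partial_vc_4$. Since the zero of $W$ is simple,
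\begin{equation}\label{eq:fold}
 |\partial_v^2c_3|\sim|\partial_vc_4|\sim1
\end{equation}
near the zero. In particular, \eqref{eq:immersion} holds with $n=4$.

\subsubsection*{Sufficiency}
On a plank $T$, each $c_j$ with $j\le4$ varies by $O(r_j)$. Freezing $c_0,c_1,c_2$ changes $c_3$ and $c_4$ by $O(r_2)$. By \eqref{eq:fold}, $v$ is confined to $O(1)$ intervals of length
\[
 L=\min\{1,\ (h\rho^{-3})^{1/2},\ h\rho^{-4}\}\ge r_2 .
\]
Thus $T$ is covered by $O(L/r_2)$ balls of radius $r_2$, and $|\pi T|\lesssim r_2L$. Away from the zeros of $W$, \eqref{eq:box} with $n=3$ gives the better bound $r_2r_3$. In all cases,
\[
 |\pi T|\lesssim\min\bigl\{h\rho^{-2},\ (h\rho^{-7/3})^{3/2},\ (h\rho^{-3})^2\bigr\}.
\]
Hence $(1/3,1/3)$, $(3/10,1/5)$, and $(1/4,1/8)$ belong to $\mathcal K$, as does $(0,0)$. Theorem~\ref{thm:maximal} gives the interior of the quadrilateral.

\subsubsection*{Necessity}
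Take $\omega_0$ with $t\in(1,2)^2$ and with $v$ at a zero of $W$ where $W_0\ne0$. At fixed $x$, the map $t\mapsto(c_0,c_1)$ has nonzero Jacobian. Hence, at fixed $(c_0,c_1)$, the map $(c_2,v)\mapsto x$ is a local diffeomorphism. We vary $(c_2,v)$ about its value at $\omega_0$ in three ways.
\begin{itemize}
\item If $|\Delta c_2|,|\Delta v|\le h$, the curves stay within $O(h)$ of $\phi_{\omega_0}$ on a fixed interval, and $x$ covers an area comparable to $h^2$. This gives $1/p\le2/q$.
\item If $|\Delta c_2|\le\rho$ and $\Delta v$ lies in a small fixed interval, they stay within $O(\rho^3)$ on an interval of length $\rho$. The area is comparable to $\rho$, so $4/p\le1+1/q$.
\item If $|\Delta c_2|\le\rho^3$ and $|\Delta v|\le\rho$, then $\Delta c_3=O(\rho^2)$ and $\Delta c_4=O(\rho)$. The curves stay within $O(\rho^5)$ on an interval of length $\rho$. The area is comparable to $\rho^4$, so $6/p\le1+4/q$.
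\end{itemize}
Large discs give $p\le q$. These four conditions define the quadrilateral.\qed

\end{document}
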